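\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\R}{{\mathbf R}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The Dvoretzky Theorem for polynomials]
{The sharp exponent in the Dvoretzky Theorem for polynomials}
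\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a real polynomial of degree $d$ in $k^{d-1+o(1)}$ variables is
constant on the unit sphere of some $k$-dimensional subspace. The exponent
$d-1$ is best possible, and the bound $O(k^d)$ conjectured by Milman follows.
\end{abstract}

\maketitle

\section*{Introduction}

According to the Dvoretzky theorem \cite{Dv}, a convex body of large dimension
has a $k$-dimensional section that is close to a ball. M.~Gromov and V.~Milman
proposed an algebraic counterpart with no error term \cite{Mi}. Let us call a
real polynomial on $\R^n$ {\it round} on a linear subspace if it is constant on
the unit sphere of this subspace. The Gromov--Milman conjecture was proved by
V.~Dol'nikov and R.~Karasev:

\begin{theorem}[\cite{DK}]
For all $d,k\ge2$ there is a least number $n(d,k)$ such that every form of
degree $d$ in $n\ge n(d,k)$ variables is round on some $k$-dimensional subspace.
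\end{theorem}

Milman also conjectured that $n(d,k)$ is of order $k^d$, see \cite{Mi} and the
remarks after Theorem 1 in \cite{DK}. In this paper we find the exponent of
growth of $n(d,k)$ for every $d$.

One has $n(2,k)=2k-1$. Characteristic classes give good bounds for $k=2$, see
\cite{Mi}, and for odd $d$, where the theorem goes back to Birch \cite{Bi} and
$n(d,k)\le k+\binom{k+d-1}{d}$ by \cite{DK}. These arguments apply to any
continuous family of forms on the fibers of the tautological bundle over the
Grassmannian. D.~Burago, S.~Ivanov and S.~Tabachnikov \cite{BIT} showed that
such a ``non-integrable'' statement fails in suitable even degrees, for all odd
$k\ge3$ and for $k=4$. Dol'nikov and Karasev avoided this obstacle by combining
averaging with a Borsuk--Ulam theorem for $2$-groups, but their proof gives no
explicit bound. For convex bodies, B.~Klartag and S.~Moshe \cite{KM} recently
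proved by a probabilistic method that the dimension depends polynomially on the
error. Their sections are round only approximately.

Our main result is the following.

\begin{theorem}\label{main}
For every $d\ge2$ and $\eps>0$ there is a constant $C=C(d,\eps)$ such that, if
$$
n\ge C\,(mk^{d-1})^{1+\eps},
$$
then any $m$ polynomials of degree at most $d$ on $\R^n$ are simultaneously
round on some $k$-dimensional subspace.
\end{theorem}

A count of parameters shows that $n\ge mk^{d-1}/(2\,d!)$ is necessary when
$k\ge2$. Thus Milman's bound holds in every degree, and the true exponent is
smaller by one:

\begin{theorem}\label{exponent}
For all $d,k\ge2$ and $\eps>0$,
$$
\frac{k^{d-1}}{2\,d!}\le n(d,k)\le C(d,\eps)\,k^{d-1+\eps}.
$$
\end{theorem}

For convex bodies defined by a form, one obtains an exact Dvoretzky theorem.

\begin{theorem}\label{norms}
Let $d\ge4$ be even and $\eps>0$. Every $n$-dimensional normed space in which
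$\|x\|^d$ is a polynomial, in particular every $n$-dimensional subspace of
$L_d$, has an isometrically Euclidean subspace of dimension at least
$c(d,\eps)\,n^{1/(d-1)-\eps}$. The exponent $1/(d-1)$ cannot be increased, even
for subspaces of $L_d$.
\end{theorem}

Let us describe the idea. If $A:\R^k\to\R^n$ is a Gaussian matrix, then the
{\it mean} of $f\circ A$ is round. If $f$ is far from every short sum of
products, one can hope to move $A$ so that $f\circ A$ itself becomes round. To
see what happens otherwise, take $f=\sum_{i\le r}q_ih_i$ with quadratic $q_i$.
It may be too expensive to make all $h_i$ round. However, if the $q_i$ take
constant values $c_i$ on a sphere, it is enough to make the single form
$\sum c_ih_i$ round. The numbers $c_i$ depend on the sphere that we are looking
for, so this is a fixed point problem. Accordingly, topology enters our proof
through Brouwer's theorem.

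After some preparations in Section \ref{prelim}, we show in Section \ref{solve}
that a ``regular'' system of equations can be solved once suitable lower order
terms are added. The closest result that we know is the criterion of
A.~Barvinok and M.~Rudelson \cite{BR} for quadratic systems, which is proved by
Fourier analysis. In Section \ref{pres} we make any system regular by adjoining
variables. This is a metric version of the regularization of polynomials
\cite{Sc,AH,LZ}, and it uses a determinantal potential in the spirit of
\cite{KN}. The fixed point argument is in Section \ref{tower}, and the lower
bounds are in Section \ref{lower}. We do not know whether one can take $\eps=0$
in Theorem \ref{main} for general $d$.

\section{Preparations}\label{prelim}

The degree $d\ge2$ is fixed throughout. We write $\Pi_Q$ for the orthogonal
projection onto a subspace $Q$, and $\|\cdot\|_\HS$ for the Hilbert--Schmidt
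norm.

A {\it weighted ring} is a real polynomial ring $P$ in finitely many variables
$y_a$, each having a weight $|a|\in\{1,\dots,d\}$. Let $P_j$ be its part of
weight $j$, let $P_+$ be the ideal generated by the variables, and put
$g_+=g-g(0)$. We use the Fock scalar product
$$
\la g,h\ra=(\partial_gh)(0),\qquad \partial_g=g(\partial/\partial y).
$$
It is invariant under orthogonal changes of variables, and $\partial_g$ is
adjoint to multiplication by $g$. The {\it splitting map}
$g\mapsto g(y^1+\dots+y^r)$ has norm at most $r^{s/2}$ on polynomials of degree
at most $s$. Its adjoint is the multiplication of $r$ polynomials. Contracting
$g(y+y')$ with $h(y')$ gives $\partial_hg$. Hence, for orthonormal
$h_1,h_2,\dots$,
\begin{equation}\label{bessel}
\sum_s\|\partial_{h_s}g\|^2\le2^d\|g\|^2,\qquad g\in P_{\le d}.
\end{equation}

A {\it system} is a subspace $R=R_1\oplus\dots\oplus R_d$ with $R_j\subset P_j$.
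We denote by $\ph_\alpha$ a homogeneous orthonormal basis of $R$, and by
$|\alpha|$ the weight of $\ph_\alpha$. The system is {\it $K$-regular} if
$$
\|\partial_g\Pi_{R_j}\|_\HS^2=\sum_{|\beta|=j}\|\partial_g\ph_\beta\|^2
\le K^{i-j}\|g\|^2\qquad\text{for } g\in P_i,\ 1\le i<j\le d .
$$
This property persists when variables are adjoined to $P$. The system is
{\it $\eta$-reduced} if $\|\Pi_{P_+R}\ph\|\le\eta\|\ph\|$ for all $\ph\in R$.
For a $0$-reduced system one has
$\partial_{\ph_\alpha}\ph_\beta=\delta_{\alpha\beta}$.

\begin{lemma}\label{gap}
Let $R$ be $0$-reduced and $K$-regular, where $K\ge2^{d+2}$. Then, for
$g\in P_j$ and $j\le d$,
$$
\|\Pi_{P_+R}\,g\|^2\le2\sum_{|\alpha|<j}\|\partial_{\ph_\alpha}g\|^2 .
$$
\end{lemma}

\begin{proof}
The operator $\cL=\sum_{|\alpha|<j}\ph_\alpha\partial_{\ph_\alpha}$ on $P_j$ is
positive semidefinite with image $(P_+R)_j$. We show that its nonzero
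eigenvalues are at least $1/2$. Put $h_\alpha=\partial_{\ph_\alpha}g$. By the
Leibniz rule,
$$
\|\cL g\|^2=\sum_{\alpha,\beta}\big\la\ph_\alpha(y^1+y^2)h_\alpha(y^3+y^4),\,
\ph_\beta(y^1+y^3)h_\beta(y^2+y^4)\big\ra .
$$
Sort the terms according to which of $y^1,y^2,y^3$ are present. Those without
$y^1$ add up to $\sum\|\partial_{\ph_\alpha}\partial_{\ph_\beta}g\|^2\ge0$.
Those with $y^1$, but missing $y^2$ or $y^3$, add up to $\sum\|h_\alpha\|^2$,
since $\partial_{\ph_\alpha}\ph_\beta=\delta_{\alpha\beta}$. In the remaining
terms, contract $\ph_\beta$ with $h_\alpha$ along $y^3$, and $\ph_\alpha$ with
$h_\beta$ along $y^2$. By regularity, the operator
$h\mapsto((\partial_h\ph_\beta)_+)_\beta$ on $P_+$ has squared norm at most
$2/K$. By the Cauchy--Schwarz inequality, these terms therefore contribute at
most $2^{d+1}K^{-1}\sum\|h_\alpha\|^2$ in absolute value. Thus
$\|\cL g\|^2\ge\frac12\sum\|h_\alpha\|^2=\frac12\la\cL g,g\ra$.
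\end{proof}

Next we recall Appell polynomials. Let $p$ be a linear functional on
$P_{\le d}$ with $p(1)=1$. The operator $g(y)\mapsto p(g(y+\cdot))$ changes $g$
only by terms of lower weight. We denote its inverse by $g\mapsto[g]_p$. If
$p(g)=\E g(Y)$ for a random vector $Y$, we also write $[g]_Y$. In terms of
formal series in $\theta$,
\begin{equation}\label{appell}
[g]_Y(y)=g(\partial_\theta)\,
\frac{e^{\la\theta,y\ra}}{\E e^{\la\theta,Y\ra}}\bigg|_{\theta=0}.
\end{equation}
For a standard Gaussian vector $\gamma$ this is the Wick polynomial $\wick g$.
The {\it symbol} of a polynomial $G(\gamma)$ is $g(z)=\E G(\gamma+z)$. One has
$G=\wick g$ and $\E G(\gamma)^2=\|g\|^2$. See \cite{Ja} for this, for Wick's
formula, and for the equivalence of moments of Gaussian polynomials of bounded
degree.

Finally, we need an estimate for contractions of tensors. We call the factors
of a tensor product of Euclidean spaces {\it legs}. A division of the legs into
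two nonempty sets, incoming and outgoing, turns a tensor into an operator,
called a {\it flattening}. A {\it network} is a connected graph without loops
with a tensor at each vertex. Each edge contracts a pair of legs, and the other
legs are {\it free}. The next lemma is known, cf.\ \cite{MS} and
\cite[Lemma 5.4]{FMPW}.

\begin{lemma}\label{network}
Let the free legs of a network be divided into nonempty incoming and outgoing
sets. Suppose that, after any one vertex is deleted, every remaining component
has a free leg. Then the vertices can be ordered so that, with all edges
directed forward, each vertex has both an incoming and an outgoing leg. For any
such order, the flattening of the network is the composition of the flattenings
of the vertices, tensored with identities. Its norm is thus at most the product
of their norms.
\end{lemma}

\begin{proof}
Add two adjacent vertices $s$ and $t$, and attach the incoming free legs to $s$
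and the outgoing ones to $t$. The new graph is $2$-connected. By \cite{LEC},
the vertices of a $2$-connected graph with an edge $st$ can be ordered from $s$
to $t$ so that every other vertex has an earlier and a later neighbor. For the
second assertion, perform the contractions in this order.
\end{proof}

\section{Solving regular systems}\label{solve}

The goal of this section is the following statement. The space of all systems
in $P$ is topologized as a disjoint union of products of Grassmannians.

\begin{proposition}\label{solution}
Let $\delta>0$, and let $N$ be large enough in terms of $d$ and $\delta$. Let
$k\le N$, and let $P$ have at most $N$ variables. Then there are a number
$\Lambda$ and a continuous map $R\mapsto p(R)$, from all systems to functionals
on $P_{\le d}$ with $p(1)=1$, with the following property.

Let $R$ be $kN^{2\delta}$-regular and $N^{-\delta}$-reduced, and let
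$x_0\in P_1$ be a unit vector orthogonal to $R_1$. Then there are forms $y_a$
of degrees $|a|$ on $\R^k$ such that $|x_0(y(e_1))|\ge1/2$ and
$$
|y(\xi)|\le\Lambda,\qquad[\ph]_{p(R)}(y(\xi))=0
\qquad\text{for all }\ph\in R,\ \xi\in S^{k-1}.
$$
\end{proposition}

Put $\eta=N^{-\delta}$. The constructions below make sense for every $R$, while
the estimates use the assumptions of the proposition. Constants $C$ depend only
on $d$ and on the degrees of the polynomials involved. These degrees will be
bounded in terms of $d$ and $\delta$.

Identify forms of degree $j$ on $\R^k$ with the space
$H_j\subset(\R^k)^{\otimes j}$ of symmetric tensors. The spaces of unknowns and
of equations are
$$
X=\bigoplus_aH_{|a|},\qquad Z=\bigoplus_jR_j\otimes H_j .
$$
For $g\in P_j$ and $h\in H_j$, define a polynomial on $X$ by
$g\{h\}(u)=\la g\circ u,h\ra$. Thus $g\{\xi^{\otimes j}\}(u)=g(u(\xi))$. Let
$\Phi:X\to Z$ be the map whose components $\Phi_\alpha$ are the $\ph\{h\}$,
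with $\ph$ and $h$ running over orthonormal bases of $R_j$ and $H_j$. We again
write $|\alpha|=j$.

Let $\cF$ be the space of polynomials on $X$ without constant term. For a
polynomial map $G:X\to Z$, let $G^{(r)}\in Z\otimes\cF^{\otimes r}$ be the part
of $G(u^1+\dots+u^r)$ in which all $r$ arguments are present. It has one
{\it equation leg} and $r$ {\it variable legs}. If $G(0)=0$, let $\|G\|_*$ be
the larger of the norms of the operators
$$
G^{(1)}:Z\to\cF,\qquad G^{(2)}:Z\otimes\cF\to\cF .
$$
Up to transposition, every flattening of $G^{(r)}$ is obtained from one of
these by splitting maps. Hence its norm is at most $C\|G\|_*$.

\begin{lemma}\label{Phi}
{\rm(a)} The polynomials $\Phi_\alpha$ are orthonormal.

{\rm(b)} A flattening of $\Phi^{(r)}$ with variable legs on both sides has norm
at most $C\eta$.

{\rm(c)} The operator $Z\to Z\otimes\cF$ given by
$e_\beta\mapsto\sum_\alpha e_\alpha\otimes(\partial_{\Phi_\alpha}\Phi_\beta)_+$
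has norm at most $C\eta$.
\end{lemma}

\begin{proof}
The linear forms $u_a(\xi)$ and $u_b(\xi')$ have scalar product
$\delta_{ab}\la\xi,\xi'\ra^{|a|}$. Hence
$$
\partial_{g\{h\}}\,g'\{h'\}=(\partial_gg')\{h\lrcorner h'\},
$$
where $\lrcorner$ is the contraction $H_i\times H_j\to H_{j-i}$, taken to be
zero if $i>j$. Indeed, for tensor powers $h,h'$ this is the chain rule, and
tensor powers span. It follows that $g\otimes h\mapsto g\{h\}$ embeds
$\bigoplus_{j\ge1}P_j\otimes H_j$ isometrically into $\cF$, which gives (a).

For (b) it suffices to bound the operator
$G\mapsto((\partial_G\Phi_\alpha)_+)_\alpha$ on $\cF$. Both variable legs of
$\Phi^{(2)}$ lie in the image of the embedding, so the operator vanishes on the
orthogonal complement of this image. Its block from $P_i\otimes H_i$ to the
equations of weight $j>i$ is the tensor product of
$g\mapsto(\partial_g\ph)_\ph$ and $h\mapsto(h\lrcorner h')_{h'}$, where $\ph$
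and $h'$ run over the bases of $R_j$ and $H_j$. The squared norms of these
factors are at most $(k\eta^{-2})^{i-j}$ and $\dim H_{j-i}\le k^{j-i}$.

Similarly, the blocks of the operator in (c) are tensor products of an isometry
$H_j\to H_i\otimes H_{j-i}$ and the map $\ph\mapsto(\partial_{\ph'}\ph)_{\ph'}$
on $R_j$, where $\ph'$ runs over the basis of $R_i$ and $i<j$. This map depends
only on $\Pi_{P_+R}\ph$, so its norm is at most $2^{d/2}\eta$ by
\eqref{bessel}.
\end{proof}

We look for a solution near a polynomial image of a standard Gaussian vector
$\gamma\in X$. Let $V_\alpha$ be the gradient of $\Phi_\alpha$, with the
component in $H_{|a|}$ multiplied by $|a|/|\alpha|$. Then the polynomial
\begin{equation}\label{V}
\la\theta,V_\alpha(\theta+w)\ra
\end{equation}
is obtained from $\Phi_\alpha(\theta+w)$ by multiplying its part of weight $i$
in $\theta$ by $i/|\alpha|$. For $w=0$ it equals $\Phi_\alpha(\theta)$. We
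regard the $V_\alpha$ as the columns of a matrix $V$. Given a polynomial map
$b:X\to Z$ with $b(0)=0$, put
$$
B=\sum_\alpha b_\alpha V_\alpha,\qquad Y=\gamma+\wick B(\gamma),\qquad
\Psi=[\Phi]_Y .
$$
The next lemma says that, up to a small error, the correction $B$ adds $b$ to
the equations.

\begin{lemma}\label{expansion}
The symbol of $\Psi(Y)$ is $\Phi+b+\cN(b)$, where
$\cN(b)=\sum_{s=1}^d\cN_s(b,\dots,b)$ has no constant term, the $\cN_s$ are
multilinear, and
$$
\|\cN_s(b_1,\dots,b_s)\|_*\le C\eta\,\|b_1\|_*\cdots\|b_s\|_* .
$$
The symbol of the matrix $d\Psi(Y)\,\wick V(\gamma)$ is $\Id+\Delta$, where
every flattening of $\Delta^{(r)}$, $r\ge0$, with the two equation legs on
opposite sides has norm at most $C\eta(1+\|b\|_*)^d$.
\end{lemma}

\begin{proof}
Let $\cK(\theta,w)=\log\E\exp\la\theta,\wick B(\gamma+w)\ra$, a formal series
in $\theta$. By Wick's formula,
$$
\cK(\theta,w)=\sum_{s\ge1}\frac1{s!}\sum_{\mathcal G}\ 
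\prod_{vv'\in\mathcal G}\big(e^{\la\partial_{w_v},\partial_{w_{v'}}\ra}-1\big)
\prod_{v=1}^s\la\theta,B(w_v)\ra\Big|_{w_v=w},
$$
where $\mathcal G$ runs over connected simple graphs on $\{1,\dots,s\}$. Since
$\E e^{\la\theta,\gamma\ra}G(\gamma)=e^{|\theta|^2/2}\E G(\gamma+\theta)$,
formula \eqref{appell} shows that the symbol of $\Psi_\beta(Y)$ is
\begin{equation}\label{symbol}
\Phi_\beta(\partial_\theta)\exp\big(\la\theta,z\ra+\cK(\theta,\theta+z)
-\cK(\theta,\theta)\big)\Big|_{\theta=0}.
\end{equation}

Expand this by the Leibniz rule. The result is a linear combination of a
bounded number of networks, with bounded coefficients. Each network has a
{\it root} $\Phi$ with the free equation leg $\beta$, and $s\le d$ pairs of
vertices $(V,b)$. The vertices of a pair are joined by their equation legs.
Here $V$ stands for the polynomial \eqref{V}, and its $\theta$-leg is joined to
the root. Every other variable leg joins the root to some $b$, or joins
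vertices of different pairs, or is free and is evaluated at $z$. A vertex with
$r$ variable legs carries $b^{(r)}$ or $\Phi^{(r)}$. For $V$ there are also the
factors $i/|\alpha|$, which increase norms at most $d$ times.

Every $b$ has a variable leg, since $b(0)=0$. Moreover, because
$\cK(\theta,\theta)$ is subtracted in \eqref{symbol}, every component left
after deleting the root has a free leg. If another vertex is deleted, the other
pairs stay attached to the root, and the partner of the deleted vertex is
attached to the root or to another pair, or has a free leg. So Lemma
\ref{network} applies.

The network with $s=0$ gives $\Phi$. Call a network {\it principal} if $s=1$
and the edge between the root and $V$ is the only variable leg of both. By
Lemma \ref{Phi}(a), it gives $b$. We claim that every other network contributes
a factor $C\eta$.

To estimate $\|\cdot\|_*$, substitute $z=z'+z''$, and declare $\beta$ and the
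$z'$-legs incoming and the $z''$-legs outgoing. The several legs of each kind
are combined into one by multiplication, which is a bounded map. Order the
vertices by Lemma \ref{network}. If the root or some $V$ has variable legs on
both sides, the claim follows from Lemma \ref{Phi}(b).

Otherwise all variable legs of the root are outgoing, and we may move the root
to the first place. Each $V$ has an incoming edge from the root. So all its
variable legs are incoming, its equation leg is outgoing, and it precedes its
partner $b$. Thus the second vertex is some $V$. Consider the operator formed
by the first two vertices together. There are four cases.

(i) The root has no other variable leg, and $V$ has no $z'$-leg. Then the
network is principal.

(ii) The root has other variable legs, and $V$ has no $z'$-leg. Then the
operator is that of Lemma \ref{Phi}(c), followed by a splitting map.

(iii) The root has no other variable leg, and $V$ has a $z'$-leg. By the
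description of \eqref{V}, the contraction is
$\frac{|\beta|}{|\alpha|}(\partial_{\Phi_\beta}\Phi_\alpha)_+(z')$. Up to the
factors $|\beta|/|\alpha|$, this is the transpose of the operator in Lemma
\ref{Phi}(c).

(iv) The root has other variable legs, and $V$ has a $z'$-leg. Then we apply
$V$ first and the root second. Both now have variable legs on both sides, and
Lemma \ref{Phi}(b) applies.

In cases (ii)--(iv) the norm is at most $C\eta$, which proves the first
assertion.

The symbol of $d\Psi_\beta(Y)\wick{V_\alpha}(\gamma)$ is obtained by replacing
$b$ with $b+\tau e_\alpha$ in the term $\cK(\theta,\theta+z)$ of \eqref{symbol}
and differentiating at $\tau=0$. The networks are as before, except that one
$V$ has no partner and has the free equation leg $\alpha$. Its component need
not have a $z$-leg, but $\alpha$ serves as its free leg. Declare $\alpha$
outgoing. The same argument applies, and the principal network gives $\Id$.
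\end{proof}

\begin{proof}[Proof of Proposition \ref{solution}]
Let $b^0=0$ and $b^{t+1}=-\Phi-\cN(b^t)$. By induction, the degree of $b^t$ is
bounded in terms of $d$ and $t$, and $\|b^{t+1}-b^t\|_*\le C\eta^t$. Take
$b=b^T$, where $T=T(d,\delta)$ is chosen below. Then $\|b\|_*\le C$, and the
symbol of $\Psi(Y)$ is $b^T-b^{T+1}$.

The construction does not depend on the orthonormal bases and commutes with the
action of $O(k)$. Hence the law of $Y$ is $O(k)$-invariant, and
$$
p(R)(g)=\E\,g(Y(\xi))
$$
does not depend on $\xi\in S^{k-1}$. It is a polynomial in the coefficients of
an orthonormal basis of $R$, so it is continuous in $R$. Appell polynomials
commute with linear substitutions, so
$[\ph\{\xi^{\otimes j}\}]_Y(u)=[\ph]_{p(R)}(u(\xi))$ for unit $\xi$. Thus any
zero $u$ of $\Psi$ solves the required equations.

We now estimate the probability that $Y$ is near a zero. Exponents $c$ below
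depend only on $d$, and not on $T$. We have $\dim X,\dim Z\le N^c$ and
$$
\E|\Psi(Y)|^2\le C\eta^{2T}\dim Z .
$$
The second moments of $Y$ and of $\wick V$ are at most $CN^c$. By the
equivalence of moments, such a bound also holds for the moments of $Y$ of order
at most $d$, and hence for the coefficients of $\Psi$.

By Wick's formula, $\E(\wick\Delta\,\wick\Delta^{\top})^r$ is a sum of networks
on $2r$ vertices, whose equation legs form a path. Ordering the vertices along
the path, we see that this matrix has norm at most $C_r\eta^{2r}$. Taking the
trace, we get $\E\|\wick\Delta\|^{2r}\le C_r\eta^{2r}\dim Z$. For a suitable
$r=r(d,\delta)$, this tends to zero as $N\to\infty$.

Finally, consider the unit linear form $u_0=x_0\{e_1\}$ on $X$. Since
$x_0\perp R_1$, the polynomials $\partial_{u_0}\Phi_\alpha$ have no constant
terms, and $\sum\|\partial_{u_0}\Phi_\alpha\|^2\le C\eta^2$ by Lemma
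\ref{Phi}(b). Therefore
$$
\E|u_0(Y)-u_0(\gamma)|^2
=\Big\|\sum_\alpha|\alpha|^{-1}b_\alpha\,\partial_{u_0}\Phi_\alpha\Big\|^2
\le C\eta^2\|b\|_*^2 .
$$

The event $|u_0(\gamma)|\ge3/4$ has probability greater than $0.4$. By Markov's
inequality, for large $N$ and some $c=c(d)$ there is a value of $\gamma$ for
which $|u_0(Y)|\ge5/8$, both $|Y|$ and $\|\wick V\|$ are at most $N^c$, and the
map $G(\zeta)=\Psi(Y+\wick V\zeta)$ from $Z$ to $Z$ satisfies
$$
|G(0)|\le N^{c-\delta T},\qquad\|dG(0)-\Id\|\le\tfrac12,\qquad
\sup_{|\zeta|\le1}\|d^2G(\zeta)\|\le N^c .
$$
Choose $T\ge(2c+1)/\delta$. Then $\zeta\mapsto\zeta-G(\zeta)$ is a
$\frac34$-contraction of the ball of radius $4N^{c-\delta T}$. Its fixed point
gives a zero of $\Psi$ within distance $4/N\le1/8$ of $Y$. This zero has the
required properties with $\Lambda=N^c+1$.
\end{proof}

\section{Regular presentations}\label{pres}

Let $S=\R[x_1,\dots,x_n]$, with all $x_i$ of weight $1$. A {\it presentation}
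is a weighted ring $P$, obtained from $S$ by adjoining variables $y_a$,
together with a graded homomorphism $\pi:P\to S$ that is the identity on $S$.
Put $I=\ker\pi$ and $J=P_+I$. The {\it system of relations} $R$ is defined by
the orthogonal decompositions $I_j=R_j\oplus J_j$. It generates $I$ and is
$0$-reduced.

Let $P'_j\subset P_j$ be spanned by the monomials of degree at least $2$. Since
$I$ is generated by the elements $y_a-\pi(y_a)$, we have $J_j=I_j\cap P'_j$,
and $\dim R_j$ is the number of adjoined variables of weight $j$. For $j\ge2$
both $P_j$ and $P'_j$ are mapped onto $S_j$. Hence $R$ depends continuously on
$\pi$.

Consider the positive semidefinite operators
$$
M_j=\sum_{|a|=j}\pi(y_a)\otimes\pi(y_a)
$$
on $S_j$, where the sum is over the adjoined variables. Every tuple
$M=(M_1,\dots,M_d)\ge0$ arises in this way, from $\dim S_j$ variables of each
weight $j$. Let $A_j=\pi\pi^*$ on $S_j$. For $j\ge2$, define $A'_j$ in the same
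way using the restriction of $\pi$ to $P'_j$, and put $A'_1=\Id$. Then
$A_j=A'_j+M_j\ge A'_j\ge\Id$. Summing over monomials, we find that in the
algebra $S\otimes S$
\begin{equation}\label{exp}
1+A_1+A_2+\dots=\exp\Big(\sum x_i\otimes x_i+M_1+\dots+M_d\Big).
\end{equation}
In particular, $A'_j$ is a polynomial in $M_1,\dots,M_{j-1}$. For $K>0$, define
$$
\cE_K(M)=\sum_{j=1}^dK^j\,(\log\det A_j-\log\det A'_j).
$$
Let $\Gamma=(\Gamma_1,\dots,\Gamma_d)$ be the gradient of $\cE_K$. We view
$\Gamma_i$ as a quadratic form on $S_i$, so that $\Gamma_i(s)$ is the
derivative with respect to $M_i$ in the direction $s\otimes s$.

\begin{lemma}\label{gradient}
For $g\in P_i$,
$$
\Gamma_i(\pi g)=K^i\dist(g,I)^2-\sum_{j>i}K^j\|\partial_g\Pi_{R_j}\|_\HS^2 .
$$
In particular, if $\Gamma\ge0$ then $R$ is $K$-regular.
\end{lemma}

\begin{proof}
For $u\in P_j$ one has $\la A_j^{-1}\pi u,\pi u\ra=\dist(u,I)^2$. For
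$u\in P'_j$ one also has $\la(A'_j)^{-1}\pi u,\pi u\ra=\dist(u,J)^2$, which is
larger by $\|\Pi_{R_j}u\|^2$. The term $j=i$ of $\cE_K$ thus contributes
$K^i\dist(g,I)^2$. For $j>i$, by \eqref{exp}, both $A_j$ and $A'_j$ have the
derivative $\sum_h\pi(gh)\otimes\pi(gh)$, where $h$ runs over an orthonormal
basis of $P_{j-i}$. So the $j$th term contributes
$-K^j\sum_h\|\Pi_{R_j}(gh)\|^2=-K^j\|\partial_g\Pi_{R_j}\|_\HS^2$.
\end{proof}

Let $M^\circ\ge0$. We call a tuple $D\ge0$ {\it $K$-critical over $M^\circ$} if,
at the point $M=M^\circ+D$, one has $\Gamma\ge0$ and $\la\Gamma,D\ra=0$.

\begin{lemma}\label{bounded}
If $M^\circ$ ranges over a bounded set and $K$ over a compact subset of
$(0,\infty)$, then the $K$-critical tuples over $M^\circ$ form a bounded set.
For some $K_*=K_*(n,d)>0$, the gradient of $\cE_{K_*}$ is positive definite at
every $M\ge0$.
\end{lemma}

\begin{proof}
Criticality is a semialgebraic condition. If the first assertion fails, the
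curve selection lemma \cite{BCR} gives a $C^1$ semialgebraic curve
$(M^\circ,K,D)(s)$, $0<s\le1$, of critical triples with $D(s)\to\infty$ as
$s\to0$. The functions $M^\circ(s)$ and $K(s)$ are bounded and semialgebraic,
so they have finite variation. Since $\la\Gamma(s),D(s')\ra\ge0$, with equality
at $s'=s$, we have $\la\Gamma,\dot D\ra=0$. By Lemma \ref{gradient},
$0\le\Gamma_i\le K^iA_i^{-1}\le K^i\,\Id$. All terms of $\cE_K$ are nonnegative,
so along the curve
$$
|\dot\cE|\le{\rm const}\cdot\big(|\dot M^\circ|+|\dot K|\,\cE\big).
$$
By Gronwall's inequality, $\cE$ is bounded. Now if $M_1,\dots,M_{j-1}$ are
bounded, then so are $A'_j$ and $\det A_j$. Since $A_j\ge\Id$, so is $M_j$.
Thus $D$ is bounded, a contradiction.

For $i<j$, the operator $\partial_g\Pi_{R_j}$ vanishes when $g\in I_i$. Using a
presentation with $\dim R_j=\dim S_j$, we get from \eqref{bessel} that
$\|\partial_g\Pi_{R_j}\|_\HS^2\le2^d\dim S_j\cdot\dist(g,I)^2$. By Lemma
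\ref{gradient}, any small $K_*$ will do.
\end{proof}

The next lemma is the main estimate of this section. It says that if a few
variables are adjoined to a regular presentation, then a slightly weaker
regularity can be restored without moving most of the old relations far.

\begin{lemma}\label{stable}
There are $\kappa\in(0,1)$ and $C$, depending only on $d$, with the following
property. Let $K\ge2^{d+2}$, and let a presentation with the tuple $M$ have
$(K/\kappa)$-regular relations $R$. Adjoin two groups of variables, which add
$M'$ and $D$ to $M$, and suppose that $D$ is $K$-critical over $M+M'$. Let
$\widetilde R$ be the new relations, and let $\nu_j$ be the rank of $\pi$ on
the span of the new variables of weight $j$. Put
$$
a_j=\|(1-\Pi_{\widetilde R})\Pi_{R_j}\|_\HS^2,\qquad W=\sum_jK^j\rk M'_j .
$$
Then $\sum K^j\nu_j\le CW$ and $\sum K^ja_j\le W$.
\end{lemma}

\begin{proof}
Write $\bar\nu=\sum K^j\nu_j$ and $\bar a=\sum K^ja_j$. Let $T$ be the kernel
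of $\pi$ on the span of the new variables, and let $R'=R\oplus T$. The system
$R'$ is $(K/\kappa)$-regular and $0$-reduced. We have $T\subset\widetilde R$
and $\dim\widetilde R_j=\dim R'_j+\nu_j$. Hence
\begin{equation}\label{angles}
\|(1-\Pi_{R'})\Pi_{\widetilde R_j}\|_\HS^2=a_j+\nu_j .
\end{equation}

Since $R\subset\widetilde I=\widetilde R\oplus\widetilde J$, Lemma \ref{gap}
for $\widetilde R$ gives
$$
a_j\le2\sum_{|\alpha|<j}\|\partial_{\widetilde\ph_\alpha}\Pi_{R_j}\|_\HS^2
\le2\sum_{i<j}(\kappa/K)^{j-i}(a_i+\nu_i).
$$
In the second inequality we replaced $\widetilde\ph_\alpha$ with its component
orthogonal to $R'$, and used regularity and \eqref{angles}. Thus
$\bar a\le2d\kappa(\bar a+\bar\nu)$. If $4d\kappa\le1$, this implies
\begin{equation}\label{abar}
\bar a\le4d\kappa\,\bar\nu .
\end{equation}

Let $r=\rk D_i$. Choose orthonormal polynomials $g_1,\dots,g_r$ of weight $i$,
orthogonal to $\widetilde I$, whose images under $\pi$ span the image of $D_i$.
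The form $\Gamma_i$ vanishes on this image. By \eqref{bessel}, the operator
$\cL=(\partial_{g_1},\dots,\partial_{g_r})$ has squared norm at most $2^d$.
Lemma \ref{gradient} and \eqref{angles} give
$$
K^ir=\sum_{j>i}K^j\|\cL\Pi_{\widetilde R_j}\|_\HS^2
\le\sum_{j>i}K^j\big(2\|\cL\Pi_{R'_j}\|_\HS^2+2^{d+1}(a_j+\nu_j)\big).
$$
By the regularity of $R'$, the first summands on the right add up to at most
$2d\kappa K^ir\le K^ir/2$. Since $\nu_i\le\rk M'_i+r$, we obtain
$$
K^i\nu_i\le W+2^{d+2}\Big(\bar a+\sum_{j>i}K^j\nu_j\Big).
$$
Descending induction on $i$ yields $\bar\nu\le C_0(W+\bar a)$ with
$C_0=C_0(d)\ge1$. Take $\kappa=1/(8dC_0)$. Then \eqref{abar} gives
$\bar\nu\le2C_0W$ and $\bar a\le W$.
\end{proof}

We shall need to keep most of the old relations exactly, and to do so
continuously.

\begin{lemma}\label{keep}
Let $0<\eta\le1/8$. To subspaces $Q$ and $R$ of a Euclidean space one can
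continuously assign a linear map $U:R\to Q+R$ such that
$\|Uv-v\|\le2\eta\|v\|$ and the subspace $Q'=UR$ has the following properties.

{\rm(a)} $Q'$ contains $R\cap Q^\perp$.

{\rm(b)} If $\dist(v,R)\le\eta\|v\|$ on an $r$-dimensional subspace of $Q$,
then $\dim(Q\cap Q')\ge r$.

{\rm(c)} $\|\cL\Pi_{Q'}\|_\HS\le2\|\cL\Pi_Q\|_\HS+2\|\cL\Pi_R\|_\HS$ for every
operator $\cL$.
\end{lemma}

\begin{proof}
Let $H=\Pi_R(1-\Pi_Q)|_R$. Fix a continuous function $\chi:[0,1]\to[0,1]$ equal
to $1$ on $[0,\eta^2]$ and to $0$ on $[4\eta^2,1]$, and put
$$
U=1-\chi(H)+\Pi_Q\,\chi(H).
$$
Then $\|Uv-v\|^2=\la H\chi(H)^2v,v\ra\le4\eta^2\|v\|^2$. On $R\cap Q^\perp$ we
have $H=1$ and $U=1$. Under the assumption of (b), $\Pi_R\Pi_Q$ has $r$ singular
values not less than $\sqrt{1-\eta^2}$. So $H$ has $r$ eigenvalues not exceeding
$\eta^2$, and $U=\Pi_Q$ on the corresponding eigenvectors. Finally, (c) follows
from the formula for $U$ and from $\|U^{-1}\|\le2$.
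\end{proof}

\section{The fixed point argument}\label{tower}

In this section we prove Theorem \ref{main}. To make a homogeneous polynomial
$\psi$ small, we adjoin a variable equal to $\psi/t$, where $t$ is small, and
regularize. The lower order terms in Proposition \ref{solution} then produce
new polynomials, which have to be made constant too, so we repeat the
procedure. Lemma \ref{stable} will show that it stops after a bounded number of
steps. Brouwer's theorem will let us use, at every step, the lower order terms
dictated by the last one.

Replace the given polynomials by their homogeneous components, and add $|x|^2$
to the list. This multiplies $m$ by at most $d+1$. So we may assume that
$f_1=|x|^2,f_2,\dots,f_m$ are forms, that $n\ge(mk^{d-1})^{1+\eps}$, and that
$n$ is large in terms of $d$ and $\eps$. Put $\eps'=\eps/(d+d\eps)$ and
$$
\lambda=\Big(\frac n{mk^{d-1}}\Big)^{1/d}\ge n^{\eps'},\qquad
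K_\ell=\kappa^\ell k\lambda,\qquad\eta_\ell=4^\ell\lambda^{-1/4},
$$
and fix an integer $L=L(d,\eps)>12/\eps'$. For large $n$ we have
$K_L\ge2^{d+2}$ and $\eta_L\le1/8$.

Define weighted rings $P^\ell$ and Euclidean spaces $E^\ell$ for
$0\le\ell\le L$, starting from $P^0=S$ and $E^0=\R^m$. To get $P^\ell$, adjoin
to $P^{\ell-1}$ two Euclidean spaces of variables in each weight $j=1,\dots,d$.
One is a copy of $S_j$. The other is a copy of $E^{\ell-1}$, whose elements are
denoted by $u^\ell_j(v)$, $v\in E^{\ell-1}$. Put
$$
E^\ell=\bigoplus_{j=1}^d\big(E^{\ell-1}\oplus P_j^{\ell-1}\big).
$$
The ring $P=P^L$ has at most $N=n^c$ variables, where $c=c(d,\eps)\ge1$. Apply
Proposition \ref{solution} to it with $\delta=\eps'/(8c)$, so that
$N^\delta\le\lambda^{1/8}$. This fixes the map $p(\cdot)$ and the number
$\Lambda$.

Call a system $Q$ in $P$ {\it admissible} if it is $kN^{2\delta}$-regular and
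$N^{-\delta}$-reduced, and $Q_1$ is orthogonal to some unit vector of $S_1$.
Admissible systems form a compact set. Given $\tau>0$, cover this set by
finitely many open sets, on the $i$th of which a single solution $y^{(i)}$ from
Proposition \ref{solution}, with $x_0\in S_1$, satisfies
\begin{equation}\label{tau}
|[\ph]_{p(Q)}(y^{(i)}(\xi))|\le\tau\|\ph\|,\qquad\ph\in Q,\ \xi\in S^{k-1}.
\end{equation}
Add to the cover the set of non-admissible systems, with $y^{(0)}=0$. Take a
subordinate partition of unity $\mu_i$, and define a functional on $P_{\le d}$
by
$$
q(Q)(g)=\sum_i\mu_i(Q)\,g(y^{(i)}(e_1)).
$$
The pair $(p(Q),q(Q))$ is continuous in $Q$. It lies in a compact convex set
$\cB$ of pairs of functionals taking the value $1$ at $1$, and $\cB$ can be
chosen independently of $\tau$.

Fix $t_1,\dots,t_L>0$. Given $(p,q)\in\cB$ and tuples $D^1,\dots,D^L\ge0$, we
construct by induction a presentation $\pi:P^\ell\to S$ with kernel $I^\ell$
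and relations $R^\ell$, a system $Q^\ell\subset I^\ell$, and a linear map
$F^\ell:E^\ell\to P^\ell_{\le d}$. The values of $F^\ell$ are the polynomials
that remain to be made constant. Start with $Q^0=R^0=0$ and
$F^0(v)=\sum v_if_i$.

At step $\ell$, there are unique linear maps
$\psi^\ell_j:E^{\ell-1}\to P_j^{\ell-1}$ such that
\begin{equation}\label{psi}
F^{\ell-1}(v)={\rm const}+\sum_{j=1}^d[\psi^\ell_j(v)]_p .
\end{equation}
Extend $\pi$ to $P^\ell$ by letting $\pi(u^\ell_j(v))=\pi(\psi^\ell_j(v))/t_\ell$,
and $\pi=(D^\ell_j)^{1/2}$ on the copy of $S_j$. Let $Q^\ell_j$ be the subspace
given by Lemma \ref{keep} for $Q^{\ell-1}_j$, $R^\ell_j$ and $\eta_\ell$. It
lies in $I^\ell_j$ and projects isomorphically onto $R^\ell_j$. So it is a
complement to $J^\ell_j$ in $I^\ell_j$, and $Q^\ell$ generates $I^\ell$.

Let $\ph_\alpha$ be a homogeneous orthonormal basis of $Q^\ell$. Write
$g\in I^\ell_j$ as $\sum\ph_\alpha h_\alpha$, where
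$h_\alpha\in P^\ell_{j-|\alpha|}$ and $\sum\|h_\alpha\|^2$ is minimal, and put
\begin{equation}\label{rho}
\rho(g)=[g]_p-\sum_\alpha\big([\ph_\alpha]_p-q([\ph_\alpha]_p)\big)h_\alpha .
\end{equation}
The map $\rho$ is linear and independent of the basis. All terms of $\rho(g)$
have weight less than $j$, and $\rho(g)$ is a constant if $g\in Q^\ell_j$.
Define $F^\ell$ on the $j$th summand of $E^\ell$ by
\begin{equation}\label{F}
F^\ell(v,g)=\rho\big(\psi^\ell_j(v)-t_\ell u^\ell_j(v)+\Pi_{Q^{\ell-1}}g\big).
\end{equation}
This completes the step. For fixed $t_1,\dots,t_\ell$, the objects of step
$\ell$ are continuous functions of $p,q,D^1,\dots,D^\ell$. For the $h_\alpha$
this holds because the map $(h_\alpha)\mapsto\sum\ph_\alpha h_\alpha$ has
constant rank.

When speaking of criticality of $D^\ell$, we mean criticality over the tuple
contributed by all the other adjoined variables of $P^\ell$.

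\begin{lemma}\label{fixed}
There are $(p,q)\in\cB$ and $D^1,\dots,D^L$ such that $p=p(Q^L)$, $q=q(Q^L)$,
and each $D^\ell$ is $K_\ell$-critical. Moreover, $D^\ell$ is bounded by a
number that does not depend on $t_{\ell+1},\dots,t_L$ or $\tau$.
\end{lemma}

\begin{proof}
For $\sigma\in[0,1]$ put $K_\ell(\sigma)=(1-\sigma)K_\ell+\sigma K_*$. Suppose
that $(p,q)\in\cB$ and that each $D^\ell$ is $K_\ell(\sigma)$-critical. If
$D^1,\dots,D^{\ell-1}$ are bounded, then so is the tuple over which $D^\ell$ is
critical, and Lemma \ref{bounded} bounds $D^\ell$. This proves the last
assertion. It also gives a number $r$, independent of $p,q,\sigma$, that bounds
$\tr D=\sum_{\ell,j}\tr D^\ell_j$.

Let $\mathcal C=\{D\ge0:\tr D\le r+2\}$. Let $\sigma$ be a continuous function
of $\tr D$, equal to $0$ on $[0,r]$ and to $1$ on $[r+1,r+2]$. Let
$\Gamma=(\Gamma^1,\dots,\Gamma^L)$, where $\Gamma^\ell$ is the gradient of
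$\cE_{K_\ell(\sigma)}$ at the presentation $P^\ell$. By Brouwer's theorem, the
map
$$
(p,q,D)\mapsto\big(p(Q^L),\ q(Q^L),\ \text{the point of $\mathcal C$ nearest to }
D-\Gamma\big)
$$
has a fixed point in $\cB\times\mathcal C$. At this point
$\la\Gamma,D'-D\ra\ge0$ for all $D'\in\mathcal C$. If $\tr D=r+2$, then
$\Gamma$ is positive definite, and $D'=0$ gives a contradiction. So
$\tr D<r+2$, and hence every $D^\ell$ is $K_\ell(\sigma)$-critical. But then
$\tr D\le r$ and $\sigma=0$.
\end{proof}

\begin{lemma}\label{stop}
At the point given by Lemma \ref{fixed}, all values of $F^L$ are constants, and
$Q^L$ is admissible.
\end{lemma}

\begin{proof}
Define $\psi^{L+1}_j$ by \eqref{psi}, and put
$W_\ell=\sum_jK_\ell^j\rk\psi^\ell_j$. Then $W_1\le dm(k\lambda)^d=dkn$. By
Lemma \ref{gradient}, $R^\ell$ is $K_\ell$-regular. So Lemma \ref{stable}
applies to step $\ell$, with $K=K_\ell$ and $W\le W_\ell$.

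In the notation of that lemma, $\dist(v,R^\ell)\le\eta_{\ell-1}\|v\|$ on a
subspace of $R^{\ell-1}_j$ of codimension at most
$a_j/\eta_{\ell-1}^2\le a_j\lambda^{1/2}$. For such $v$ and for the map $U$ of
the previous step,
$$
\dist(Uv,R^\ell)\le3\eta_{\ell-1}\|v\|\le\eta_\ell\|Uv\| .
$$
By Lemma \ref{keep}(b), the codimension of $Q^{\ell-1}_j\cap Q^\ell_j$ in
$Q^{\ell-1}_j$ is at most $a_j\lambda^{1/2}$. Also, if $\psi^\ell_j(v)=0$, then
$u^\ell_j(v)$ lies in $R^\ell$ and is orthogonal to $Q^{\ell-1}$, so it lies in
$Q^\ell$. Therefore, modulo constants, the map \eqref{F} has rank at most
$\rk\psi^\ell_j+a_j\lambda^{1/2}$. Its values have weight less than $j$. Hence
$$
\rk\psi^{\ell+1}_i\le\sum_{j>i}\big(\rk\psi^\ell_j+a_j\lambda^{1/2}\big),
$$
and for large $n$
$$
W_{\ell+1}\le\frac2{K_\ell}\,(1+\lambda^{1/2})\,W_\ell\le\lambda^{-1/4}W_\ell .
$$
Since $k\le n$, it follows that $W_{L+1}\le dn^2\cdot n^{-\eps'L/4}<1$. So all
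$\psi^{L+1}_j$ vanish, which is the first assertion.

By Lemma \ref{keep}(c) and induction, $Q^L$ is $4^{-L-1}K_L$-regular. It is
$4\eta_L$-reduced, because $P_+Q^L=J^L$ is orthogonal to $R^L$. For large $n$
we have $4^{-L-1}K_L\ge kN^{2\delta}$ and $4\eta_L\le N^{-\delta}$. Finally, by
Lemma \ref{stable}, the images under $\pi$ of all adjoined variables of weight
$1$ span a space of dimension at most
$$
C\sum_\ell W_\ell/K_\ell\le C(d,\eps)\,n/\lambda<n .
$$
A unit vector of $S_1$ orthogonal to this space is orthogonal to $I^L_1$, and
hence to $Q^L_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the point given by Lemma \ref{fixed}. Let $\Sigma$ be the set of all
points $y^{(i)}(\xi)$ with $\xi\in S^{k-1}$ and $\mu_i(Q^L)>0$. By Lemma
\ref{stop}, the index $i=0$ does not occur. Let $\omega_\ell$ be the largest
oscillation on $\Sigma$ of the polynomials $[\ph]_p$ and $F^\ell(v)$, for
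$\ph\in Q^\ell$ and $v\in E^\ell$ of norm at most $1$. By \eqref{tau} and Lemma
\ref{stop}, $\omega_L\le2\tau$.

Since $q$ is an average over points of $\Sigma$, each factor
$[\ph_\alpha]_p-q([\ph_\alpha]_p)$ in \eqref{rho} is at most $\omega_\ell$ in
absolute value on $\Sigma$. Recall that $\Sigma$ lies in the ball of radius
$\Lambda$. By \eqref{rho} and \eqref{F}, the oscillations of
$$
[\ph]_p\quad(\ph\in Q^{\ell-1})\qquad\text{and}\qquad
[\psi^\ell_j(v)-t_\ell u^\ell_j(v)]_p
$$
are bounded by a multiple of $\omega_\ell$, for unit $\ph$ and $v$. The
oscillation of $[u^\ell_j(v)]_p$ is at most $2\Lambda$. Now \eqref{psi} gives
$$
\omega_{\ell-1}\le C_\ell\,\omega_\ell+2d\Lambda t_\ell .
$$
By continuity and the last assertion of Lemma \ref{fixed}, $C_\ell$ can be
chosen independently of $t_{\ell+1},\dots,t_L$ and $\tau$. Choosing $t_1$, then
$t_2$, and so on, and finally $\tau$, we make $\omega_0$ as small as we wish.

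The $x$-coordinates of a solution $y^{(i)}$ form a linear map $A:\R^k\to\R^n$
with $1/2\le\|A\|\le\Lambda$, and every $f_s\circ A$ has oscillation at most
$\omega_0$ on $S^{k-1}$. The number $\Lambda$ does not depend on the $t_\ell$ or
on $\tau$. By compactness, there is a nonzero $A$ for which every $f_s\circ A$
is constant on $S^{k-1}$. Since $f_1=|x|^2$, this $A$ is a multiple of an
isometric embedding. Since the $f_s$ are homogeneous, they are all round on its
image.
\end{proof}

\section{Lower bounds and Euclidean sections}\label{lower}

The lower bounds come from the usual count of parameters, cf.\ \cite{DK}.

\begin{proof}[Proof of Theorem \ref{exponent}]
The upper bound is Theorem \ref{main} with $m=1$. The $m$-tuples of forms of
degree $d$ that are round on a given $k$-dimensional subspace form a linear
space of codimension at least
$$
m\Big(\binom{k+d-1}d-1\Big)\ge\frac{mk^d}{2\,d!}.
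$$
The Grassmannian has dimension less than $kn$. So these spaces can cover all
$m$-tuples only if $n\ge mk^{d-1}/(2\,d!)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{norms}]
For the first assertion, choose any Euclidean structure and apply Theorem
\ref{exponent} to the form $\|x\|^d$.

The forms whose restriction to some $k$-dimensional subspace is a power of a
quadratic form make up a semialgebraic set of codimension at least
$$
\binom{k+d-1}d-\binom{k+1}2-k(n-k)\ge\frac{k^d}{d!}-kn .
$$
This is positive if $k^{d-1}>d!\,n$. On the other hand, $d$th powers of linear
forms span the space of forms of degree $d$, so their positive definite sums
fill a set with nonempty interior. Each such sum is the $d$th power of the norm
of an $n$-dimensional subspace of $L_d$. Hence some such subspace has no
Euclidean subspace of dimension greater than $(d!\,n)^{1/(d-1)}$.
\end{proof}

\end{document}
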